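\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\la\!\la}
\newcommand{\rra}{\ra\!\ra}
\newcommand{\eps}{\varepsilon}
\newcommand{\calU}{\mathcal U}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frm}{\mathfrak m}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title[Non-amenable quotients of Golod-Shafarevich algebras]
{Non-amenable quotients of Golod-Shafarevich algebras and the von Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

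\begin{abstract}
We show that a Golod-Shafarevich algebra over an arbitrary field has a non-amenable quotient. This solves the von Neumann problem for associative algebras and for Lie algebras over every field: there are finitely generated non-amenable algebras of both kinds which have no non-commutative free subalgebras, even after extension of scalars. It also follows that Golod's original groups are non-amenable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The von Neumann problem for algebras}
Amenability of algebras was studied by Elek~\cite{El}, Gromov~\cite{Gr} and Bartholdi~\cite{Ba1}. It is defined by the F\o lner condition, with dimension in place of cardinality. All modules in this paper are right modules.

\begin{Definition} Let $B$ be an associative algebra over a field $K$.
\begin{enumerate}
\item[(a)] Let $S$ be a finite subset of $B$ and $\eps>0$. A $B$-module $M$ is \textit{$(S,\eps)$-expanding} if
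$$\dim (W+WS)\geq (1+\eps)\dim W$$
for every finite-dimensional subspace $W$ of $M$. Here $WS=\sum_{s\in S}Ws$.
\item[(b)] The algebra $B\neq 0$ is \textit{non-amenable} if, as a module over itself, it is $(S,\eps)$-expanding for some $S$ and $\eps$.
\item[(c)] A Lie algebra $L$ is \textit{non-amenable} if its universal enveloping algebra $\calU(L)$ is.
\end{enumerate}
\end{Definition}

The free associative algebra of rank two is non-amenable, and so is every Lie algebra containing a free Lie algebra of rank two. The \textit{von Neumann problem} asks whether a non-amenable object must contain a free subobject of rank two. For groups it was solved in the negative by Ol'shanskii~\cite{Ol}.

For algebras the following is known. Bell and Greenfeld~\cite{BG} gave a positive answer for monomial algebras. Group algebras of non-amenable groups are non-amenable~\cite{Ba1}, but the absence of free subgroups does not exclude free subalgebras. Over a countable field, Smoktunowicz~\cite{Sm} constructed a nil algebra which acquires a free subalgebra after a transcendental extension of scalars. Viewed as a Lie algebra, it is non-amenable and has no free subalgebra of rank two, but its non-amenability is still caused by a free subalgebra over a larger field. We are not aware of an earlier counterexample over $\mathbb C$, associative or Lie, or of one over any field which survives extension of scalars. We prove the following.

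\begin{Theorem}\label{thm:vN}
Let $K$ be any field and $m\geq 2$. There exist an associative $K$-algebra $N$ (without unit) and a Lie $K$-algebra $L$, each generated by $m+1$ elements, such that
\begin{itemize}
\item[(i)] $N$ and $L$ are non-amenable;
\item[(ii)] for every field extension $K'/K$, all $m$-generated subalgebras of $N\otimes K'$ and of $L\otimes K'$ are nilpotent.
\end{itemize}
\end{Theorem}

Infinite-dimensional algebras satisfying (ii) go back to Golod~\cite{Go1,Go2}. The point is to prove (i), and we shall deduce it from the Golod-Shafarevich condition alone.

\subsection{Golod-Shafarevich algebras and the main theorem}
Let $U$ be a finite set, and assign to each $u\in U$ a positive integer $\deg u$. Let $F=K\lla U\rra$ be the algebra of non-commutative power series in $U$, and let $F_n$ be the ideal of series involving only monomials of degree at least $n$. For $f\neq 0$, let $\deg f$ be the largest $n$ with $f\in F_n$. For a countable set $R\subseteq F\setminus\{0\}$ put $H_R(t)=\sum_{r\in R}t^{\deg r}$.

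\begin{Definition}
Let $R\subseteq F_1\setminus\{0\}$ be countable, let $I$ be the closed ideal generated by $R$, and let $A=F/I$. Write $A_n$ for the image of $F_n$ in $A$.
\begin{enumerate}
\item[(a)] Let $t\in(0,1)$. We call $A$ a \textit{Golod-Shafarevich (GS) algebra with surplus $\mu$ at $t$} if
$$\mu=H_U(t)-H_R(t)-1>0.$$
\item[(b)] If, in addition, $R$ consists of homogeneous polynomials, the dense subalgebra $K\la U\ra/(R)$ of $A$ is called a \textit{graded GS algebra}.
\item[(c)] A finite subset $S$ of $A_1$ \textit{generates} $A$ if the unital subalgebra generated by $S$ is dense in $A$.
\end{enumerate}
\end{Definition}

Since generators may have different degrees, this is the condition called `generalized' in \cite{Er}. GS algebras are infinite-dimensional \cite{GSh,Vi} and have exponential growth. Here is our main result.

\begin{Theorem}\label{thm:main}
Let $A$ be a GS algebra over any field, with surplus $\mu$ at $t$, and let $S$ generate $A$. Then $A$ has a two-sided ideal $J\neq A$ such that $A/J$ is $(S,\mu/t)$-expanding. In particular, the subalgebra generated by $S$ has a non-amenable quotient.
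\end{Theorem}

\begin{Remark}
(1) The ideal $J$ is not claimed to be closed.

(2) Suppose that $|U|=d$ and all generators have degree $1$. If $R=\emptyset$, then $\mu/t\to d-1$ as $t\to 1$, which is the exact expansion constant of the free algebra. If $R$ consists of $r$ elements of $F_2$ and $1<r<d^2/4$, then $t=1/\sqrt r$ gives $\mu/t\geq d-2\sqrt r$.

(3) One cannot always take $J=0$. If $|U|\geq 2$ and $w$ is a long monomial, then $R=\{wu:u\in U\}$ defines a GS algebra in which $w$ spans a one-dimensional right ideal.
\end{Remark}

For Lie algebras and groups there is no need to pass to a quotient.

\begin{Theorem}\label{thm:Lie}
Let $B=K\la U\ra/(R)$ be a graded GS algebra with surplus $\mu$ at $t$, and let $L$ be the Lie subalgebra of $B$ generated by $U$. Then $\calU(L)$ is $(U,\mu/t)$-expanding. In particular, every Lie algebra with a homogeneous presentation satisfying the GS condition is non-amenable.
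\end{Theorem}

\begin{Theorem}\label{thm:groups}
Let $A$ be a GS algebra with surplus $\mu$ at $t$, and let $\Gamma$ be a finitely generated subgroup of $1+A_1$ which spans a dense subspace of $A$. Then for every finite generating set $\Sigma$ of $\Gamma$ and every finite subset $T$ of $\Gamma$,
$$|T\cup T\Sigma|\geq (1+\mu/t)\,|T|.$$
In particular, $\Gamma$ is non-amenable.
\end{Theorem}

The closest earlier result is Ershov's theorem \cite{Er} that GS groups have infinite Kazhdan quotients and hence are non-amenable. A uniform version is proved in Appendix~A of \cite{Er}, written jointly with Jaikin-Zapirain. These results concern the case $A=\mathbb F_p[[G]]$, where the relators of $A$ come from relators of a pro-$p$ group $G$. In that case Theorem~\ref{thm:groups} gives a proof of non-amenability without property $(T)$, as asked for in the problem list of \cite{Er2}.

Theorem~\ref{thm:groups} also covers groups to which \cite{Er} does not apply. Golod's original groups \cite{Go1} are generated by the elements $1+u$ in a nil GS algebra, and the presentation of that algebra does not provide a presentation of the group. We now see that they are non-amenable in every characteristic. Another consequence is the following inequality, which in positive characteristic follows from \cite{Er}.

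\begin{Corollary}\label{cor:betti}
Let $\Gamma$ be a finitely generated amenable group, $K$ any field and $b_i=\dim H_i(\Gamma,K)$. If $b_1\geq 3$, then $b_2\geq b_1^2/4$.
\end{Corollary}

\subsection{Two approaches that do not work}
One might hope to derive Theorem~\ref{thm:main} from exponential growth. However, there are amenable graded algebras of exponential growth \cite{BG}, and Bartholdi recently constructed an amenable Lie algebra of exponential growth \cite[Theorem~6.1]{Ba2}.

One might also try to impose the relations of a Kazhdan group, as in \cite{Er}. Property $(T)$ does give expansion of subspaces in unitary representations \cite{LZ}, but not in the algebras considered here. For instance, the congruence subgroup of level $p$ in $SL_3(\mathbb Z)$ is Kazhdan, while its graded group algebra over $\mathbb F_p$ has polynomial growth and so is amenable.

\subsection{Outline of the proof}
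Step~(1) below resembles the finitary form of the GS inequality \cite[\S~3.4]{Er}. When a pro-$p$ group is replaced by an open subgroup, the surplus gets multiplied by a weighted version of the index (see also the weighted Schreier formula in \cite{EJ}). Thus, far enough down, there is room for many additional relators. We prove a similar inequality with right ideals of finite codimension in place of open subgroups, and we spend the surplus on the boundaries of F\o lner subspaces. There are three steps.

\begin{itemize}
\item[(1)] We show that if $M=A/EA$ is nonzero and finite-dimensional, then the total weight of $E$ exceeds $\mu$ times the weighted dimension of $M$ (Proposition~\ref{prop:finitary}).
\item[(2)] Starting from $A$, we repeatedly factor out submodules generated by minimal non-expanding subspaces. What remains is an expanding quotient $A/J$. We have to show that it is nonzero.
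\item[(3)] If $J=A$, we go through the removed subspaces in reverse order. This time we keep each of them and kill only its boundary. The result is a finite-dimensional module whose relators are too light, contrary to Step~(1).
\end{itemize}

The count in Step~(1) follows Vinberg's proof \cite{Vi} of the filtered GS inequality. Step~(3) is a weighted linear relative of the vanishing of rank gradient for amenable groups \cite{La,AJN}. The use of minimal non-expanding subspaces is the standard device behind Harder-Narasimhan filtrations and Petridis' proof of the Pl\"unnecke inequalities \cite{Pe}. Theorems~\ref{thm:Lie} and~\ref{thm:groups} are deduced from Theorem~\ref{thm:main} using the classical fact that, over a Hopf algebra, the tensor product of any module with the regular module is free.

\subsection{Organization of the paper}
Section~2 contains notation and two elementary lemmas. Step~(1) is carried out in Section~3, and Steps~(2) and~(3) in Section~4. In Section~5 we prove the remaining results stated above.

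\section{Filtered modules and expansion}

Throughout Sections~2--4, $A=F/I$ is a GS algebra with surplus $\mu$ at $t$, and $S\subset A_1$ generates $A$. Each $A/A_n$ is finite-dimensional, $A=\varprojlim A/A_n$, and every element of $A\setminus A_1$ is invertible.

\subsection{Admissible modules}

\begin{Definition}
(a) An \textit{admissible module} is a module $M=A/\sigma$, where $\sigma$ is a finitely generated right ideal. We write $M_n$ for the image of $A_n$ in $M$ and put
$$c_n(M)=\dim M/M_n,\qquad H_M(t)=\sum_{n\geq 0}\dim(M_n/M_{n+1})\,t^n.$$
By convention $c_n(M)=0$ for $n\leq 0$.

(b) A \textit{system of relators} in $M$ is a sequence $E=(E_n)_{n\geq 0}$, where $E_n$ is a finite family of elements of $M_n$ and almost all $E_n$ are empty. We denote by $EA$ the submodule generated by all these elements and put
$$e_n(E)=|E_0|+\dots+|E_n|,\qquad H_E(t)=\sum_{n\geq 0}|E_n|\,t^n.$$
\end{Definition}

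The quotient of an admissible module $M$ by a finitely generated submodule is admissible. A system of relators in such a quotient lifts to a system in $M$ with the same numbers $|E_n|$. If $M$ is finite-dimensional, then
\begin{equation}\label{eq:series}
H_M(t)=(1-t)\sum_{n\geq 1}c_n(M)t^{n-1},\qquad H_E(t)=(1-t)\sum_{n\geq 0}e_n(E)t^{n}.
\end{equation}

\begin{Lemma}\label{lem:closed}
Let $M$ be an admissible module, $P$ a finitely generated submodule and $W$ a finite-dimensional subspace of $M$. The following hold:
\begin{itemize}
\item[(a)] $\bigcap_n (W+P+M_n)=W+P$.
\item[(b)] If $WS\subseteq W+P$, then $W+P$ is a submodule of $M$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Taking preimages, we may assume that $M=A$. Let $P=p_1A+\dots+p_kA$, and let $x$ lie in the intersection. For each $n$, the tuples $(w,a_1,\dots,a_k)\in W\times (A/A_n)^k$ with $x\equiv w+\sum p_ia_i \pmod{A_n}$ form a non-empty affine subspace. An inverse system of non-empty finite-dimensional affine spaces has non-empty limit. Since $A$ is complete, $x\in W+P$.

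(b) The subspace $W+P$ is invariant under the subalgebra generated by $S$, which maps onto each $A/A_n$. Hence $(W+P)A\subseteq W+P+M_n$ for all $n$, and (a) applies.
\end{proof}

\subsection{Extensions of expanding modules}
The next lemma holds over any algebra. Note that submodules of expanding modules are expanding.

\begin{Lemma}\label{lem:ext}
Let $M=M^0\supseteq M^1\supseteq\dots$ be a chain of submodules with $\bigcap M^n=0$. If every $M^n/M^{n+1}$ is $(S,\eps)$-expanding, then so is $M$. In particular, direct sums of $(S,\eps)$-expanding modules are $(S,\eps)$-expanding.
\end{Lemma}

\begin{proof}
For a finite-dimensional subspace $X$ of $M$, let $X^n$ be the image of $X\cap M^n$ in $M^n/M^{n+1}$. Then $\dim X=\sum_n\dim X^n$. If $Y=W+WS$, then $Y^n\supseteq W^n+W^nS$, so $\dim Y^n\geq(1+\eps)\dim W^n$. Summing over $n$ proves the first assertion. The second one follows, since a finite-dimensional subspace of a direct sum lies in finitely many summands.
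\end{proof}

\section{Right ideals of finite codimension}

The following is the module counterpart of the finitary inequality of \cite[\S~3.4]{Er}.

\begin{Proposition}\label{prop:finitary}
Let $E$ be a system of relators in $A$ such that $M=A/EA$ is nonzero and finite-dimensional. Then
$$H_E(t)\geq 1+\mu H_M(t).$$
\end{Proposition}

\begin{proof}
Put $\frm=F_1$ and $c_n=c_n(M)$, and let $\tau$ be the preimage of $EA$ in $F$. Since $M\neq 0$, we have $\tau\subseteq\frm$. Lift each $e\in E_j$ to an element $\tilde e\in F_j$.

Fix $n\geq 1$. Every element of $\frm$ can be written uniquely as $\sum_{u\in U}f_uu$ with $f_u\in F$. Therefore
$$\tau\frm+F_n=\bigoplus_{u\in U}(\tau+F_{n-\deg u})\,u,$$
where $F_j=F$ for $j\leq 0$. It follows that $\frm/(\tau\frm+F_n)$ has dimension $\sum_u c_{n-\deg u}$. On the other hand, $\frm/(\tau+F_n)$ has dimension $c_n-1$. Hence the space $Q=(\tau+F_n)/(\tau\frm+F_n)$ has dimension
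$$\dim Q=\sum_{u\in U}c_{n-\deg u}-c_n+1.$$

We now bound $\dim Q$ from above. Modulo $F_n$, the right ideal $\tau$ is spanned by the elements $\tilde ef'$ and $frf'$, where $f,f'\in F$ and $r\in R$. Since $\tilde e$ and $fr$ lie in $\tau$, modulo $\tau\frm$ we may replace $f'$ by its constant term. So $Q$ is spanned by the elements $\tilde e$ and $fr$. If $e\in E_j$ with $j\geq n$, then $\tilde e$ vanishes in $Q$. For fixed $r\in R$, the linear map $F\to Q$ given by $f\mapsto fr$ kills $F_{n-\deg r}$, and it kills $\tau$ because $r\in\frm$. Its image thus has dimension at most $c_{n-\deg r}$. We conclude that
$$\sum_{u\in U}c_{n-\deg u}-c_n+1\leq e_{n-1}(E)+\sum_{r\in R}c_{n-\deg r}.$$
Multiply by $(1-t)t^{n-1}$ and sum over $n\geq 1$. By \eqref{eq:series} we obtain
$$H_U(t)H_M(t)-H_M(t)+1\leq H_E(t)+H_R(t)H_M(t),$$
which is the required inequality.
\end{proof}

\section{Constructing non-amenable quotients}

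In this section we prove Theorem~\ref{thm:main}. We put $\eps=\mu/t$, and `expanding' will mean $(S,\eps)$-expanding.

\subsection{Thin subspaces}
The image of a non-expanding subspace under a homomorphism may well be expanding. We therefore work with a stronger condition, which is inherited by images.

\begin{Definition}
A finite-dimensional subspace $W$ of an $A$-module is \textit{thin} if for every subspace $X\subseteq W$,
\begin{equation}\label{eq:thin}
\dim\frac{W+WS}{X+XS}\leq(1+\eps)\dim\frac{W}{X}.
\end{equation}
A module $P$ is \textit{layered} if it has a finite chain of submodules $0=P^{0}\subseteq P^{1}\subseteq\dots\subseteq P^{k}=P$ in which every factor $P^{j}/P^{j-1}$ is generated by a thin subspace.
\end{Definition}

\begin{Lemma}\label{lem:thin}
The following hold:
\begin{itemize}
\item[(a)] If $\dim(W+WS)<(1+\eps)\dim W$, then $W$ contains a nonzero thin subspace.
\item[(b)] The image of a thin subspace under a module homomorphism is thin.
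\item[(c)] The class of layered modules is closed under homomorphic images and extensions.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Replacing $W$ by a subspace, we may assume that $\dim(X+XS)\geq(1+\eps)\dim X$ for every proper subspace $X$ of $W$. Subtracting this from the inequality for $W$ gives \eqref{eq:thin}. For $X=W$ there is nothing to check.

(b) Let $\varphi$ be a homomorphism, $W'=\varphi(W)$ and $X'\subseteq W'$. Put $X=W\cap\varphi^{-1}(X')$. Then $W'/X'\cong W/X$, and $(W'+W'S)/(X'+X'S)$ is a quotient of $(W+WS)/(X+XS)$.

(c) Closure under images follows from (b), and closure under extensions is clear.
\end{proof}

\begin{Lemma}\label{lem:radical}
Let $J$ be the union of all layered right ideals of $A$. Then $J$ is a two-sided ideal, and $A/J$ is expanding.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:thin}(c), the sum of two layered right ideals is layered. So $J$ is a right ideal, and every finite-dimensional subspace of $J$ lies in a layered right ideal. If $P$ is layered and $a\in A$, then $aP$ is a homomorphic image of $P$. Hence $J$ is two-sided.

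Suppose that $A/J$ is not expanding. Then there is a finite-dimensional subspace $W$ of $A$ such that $W\cap J=0$ and the image of $W+WS$ in $A/J$ has dimension less than $(1+\eps)\dim W$. Choose a layered right ideal $P$ containing $(W+WS)\cap J$. The images of $W+WS$ in $A/P$ and in $A/J$ have the same dimension. By Lemma~\ref{lem:thin}(a), some nonzero subspace $W'$ of $W$ has thin image in $A/P$. Then $P+W'A$ is layered, so $W'\subseteq J$, a contradiction.
\end{proof}

\subsection{Cutting along a thin subspace}
We next turn a thin subspace into a submodule by adding relators. These relators may kill part of the subspace, or push it deeper into the filtration. We therefore choose them one degree at a time, so that their weight is controlled by the part which survives.

\begin{Lemma}\label{lem:cut}
Let $W$ be a thin subspace of an admissible module $M$. There is a system of relators $E$ in $M$ such that
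\begin{itemize}
\item[(i)] $WA=W+EA$;
\item[(ii)] $e_n(E)\leq\eps\,\big(c_n(M/EA)-c_n(M/WA)\big)$ for all $n\geq 0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Put $Y=W+WS$. Suppose that $E_j\subseteq M_j\cap WA$ has been chosen for all $j<n$, and set
\begin{gather*}
Z_n=\sum_{j<n}\ \sum_{e\in E_j}eA_1,\\
Y_n=Y\cap(W+Z_n+M_n),\qquad Y_n'=Y\cap(W+Z_n+M_{n+1}).
\end{gather*}
Choose elements of $Y_n$ forming a basis of $Y_n/Y_n'$. For each of these elements $y$, choose $e_y\in M_n$ with $y-e_y\in W+Z_n$, and let $E_n$ be the family of all $e_y$. Since $Y+Z_n\subseteq WA$, we have $E_n\subseteq WA$, and the induction continues.

As $E_nA_1\subseteq M_{n+1}$, we have $Z_{n+1}+M_{n+1}=Z_n+M_{n+1}$, that is, $Y_{n+1}=Y_n'$. Also $Y_0=Y$. Therefore
\begin{equation}\label{eq:en}
e_n(E)=\dim Y/Y_{n+1}.
\end{equation}
In particular, only finitely many $E_n$ are non-empty.

(i) Every chosen $y$ lies in $W+EA$, and the elements chosen before step $n$ span $Y$ modulo $Y_n$. Hence $Y\subseteq W+EA+M_n$ for all $n$. By Lemma~\ref{lem:closed}, $W+EA$ contains $Y$ and is a submodule. Since $W\subseteq W+EA\subseteq WA$, it equals $WA$.

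(ii) Fix $n$ and let $X=W\cap(EA+M_n)$. By (i),
\begin{equation}\label{eq:WX}
c_n(M/EA)-c_n(M/WA)=\dim\frac{W+EA+M_n}{EA+M_n}=\dim W/X.
\end{equation}
Since $S\subseteq A_1$ and $E_jA_1\subseteq M_{n+1}$ for $j\geq n$, we have $XS\subseteq Z_n+M_{n+1}$. Thus
\begin{equation}\label{eq:incl}
W+XS\subseteq Y_{n+1}.
\end{equation}
Next, $X+XS$ lies in the submodule $EA+M_n$, so $W\cap(X+XS)=X$. Hence $(W+XS)/(X+XS)\cong W/X$, and \eqref{eq:thin} yields
$$\dim\frac{Y}{W+XS}=\dim\frac{Y}{X+XS}-\dim\frac WX\leq\eps\dim\frac WX.$$
Together with \eqref{eq:en}, \eqref{eq:WX} and \eqref{eq:incl}, this proves (ii).
\end{proof}

\begin{Proposition}\label{prop:layered}
Let $M$ be an admissible layered module. There is a system of relators $E$ in $M$ such that $M/EA$ is finite-dimensional and
$$e_n(E)\leq\eps\, c_n(M/EA)\quad\mbox{for all } n\geq 0.$$
\end{Proposition}

\begin{proof}
We use induction on the length $k$ of a chain as in the definition of a layered module. If $k=0$, then $M=0$ and the empty system will do.

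Let $k\geq 1$, and let $W$ be a thin subspace generating the first term of the chain. The module $M/WA$ is admissible and has a chain of length $k-1$. Apply the induction hypothesis to it, and lift the resulting system to a system $E'$ in $M$. Then $Q=M/(WA+E'A)$ is finite-dimensional and $e_n(E')\leq\eps\,c_n(Q)$ for all $n$.

Let $M'=M/E'A$, and let $W'$ be the image of $W$ in $M'$. Then $M'/W'A=Q$, and $W'$ is thin by Lemma~\ref{lem:thin}(b). Let $E''$ be the system given by Lemma~\ref{lem:cut} for the pair $(M',W')$. Define $E$ by joining $E'$ with a lift of $E''$ to $M$, so that $M/EA=M'/E''A$. By Lemma~\ref{lem:cut}(i), this module has dimension at most $\dim Q+\dim W'$. By Lemma~\ref{lem:cut}(ii),
$$e_n(E)=e_n(E')+e_n(E'')\leq\eps\,c_n(Q)+\eps\,\big(c_n(M/EA)-c_n(Q)\big)=\eps\,c_n(M/EA).\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:radical}, it remains to show that $J\neq A$. Suppose that $J=A$. Then $1$ lies in a layered right ideal, so the module $A$ is layered. Let $E$ be the system given by Proposition~\ref{prop:layered} for this module, and put $M=A/EA$. Since $c_0(M)=0$, the family $E_0$ is empty. Hence $EA\subseteq A_1$ and $M\neq 0$. By \eqref{eq:series},
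$$H_E(t)\leq\eps(1-t)\sum_{n\geq 1}c_n(M)t^n=\eps\, tH_M(t)=\mu H_M(t).$$
This contradicts Proposition~\ref{prop:finitary}.

Finally, the unital subalgebra of $A/J$ generated by $S$ is nonzero and is expanding as a module over itself, so it is non-amenable. \qed

\section{Lie algebras, groups and the von Neumann problem}

\subsection{From a module to the regular module}

\begin{Proposition}\label{prop:hopf}
Let $H$ be a Hopf algebra whose augmentation ideal $\fra$ satisfies $\bigcap\fra^n=0$, and let $S$ be a finite subset of $H$. If some nonzero $H$-module $M$ is $(S,\eps)$-expanding, then so is $H$.
\end{Proposition}

\begin{proof}
Let $H$ act on $M\otimes H$ by $(v\otimes h)x=\sum vx_{(1)}\otimes hx_{(2)}$. The subspaces $M\otimes\fra^n$ are submodules with zero intersection. Since $H$ acts on $\fra^n/\fra^{n+1}$ through the counit, each factor $M\otimes(\fra^n/\fra^{n+1})$ is a direct sum of copies of $M$. By Lemma~\ref{lem:ext}, $M\otimes H$ is $(S,\eps)$-expanding.

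Fix a nonzero $v\in M$, and consider the module homomorphism $H\to M\otimes H$ given by $x\mapsto\sum vx_{(1)}\otimes x_{(2)}$. Let $\iota$ be the antipode. Composing with the linear map $v'\otimes h\mapsto\sum v'\iota(h_{(1)})\otimes h_{(2)}$, we get $x\mapsto v\otimes x$. So $H$ embeds in $M\otimes H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
Let $A$ be the completion of $B$, and apply Theorem~\ref{thm:main} with $S=U$. Via the homomorphism $\calU(L)\to B\to A$, the quotient $A/J$ is a nonzero $(U,\mu/t)$-expanding $\calU(L)$-module. Since $L$ is positively graded, the powers of the augmentation ideal of $\calU(L)$ have zero intersection, and Proposition~\ref{prop:hopf} applies.

If $R$ consists of homogeneous Lie polynomials, then $B$ is the enveloping algebra of the Lie algebra $\la U\mid R\ra$, which coincides with $L$ by the Poincar\'e-Birkhoff-Witt theorem. This proves the last assertion.
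\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $S=\{\gamma-1:\gamma\in\Sigma\}$. Since $\gamma^{-1}=\sum_{n\geq 0}(1-\gamma)^n$, the closed unital subalgebra generated by $S$ contains $\Gamma$. So $S$ generates $A$, and Theorem~\ref{thm:main} provides a nonzero $(S,\mu/t)$-expanding $K[\Gamma]$-module.

We check that the augmentation ideal $\fra$ of $K[\Gamma]$ satisfies $\bigcap\fra^n=0$. Let $\gamma_1,\dots,\gamma_k\in\Gamma$ be distinct, and choose $n\geq 1$ such that their images $v_1,\dots,v_k$ in $V=A/A_n$ are distinct. All $v_i$ have constant term $1$, so they are pairwise non-proportional. Hence the vectors $v_i^{\otimes k}=(1^{\otimes k})\gamma_i$ are linearly independent in $V^{\otimes k}$. The group $\Gamma$ acts on $V$, and therefore on $V^{\otimes k}$, by unitriangular matrices in a suitable basis. So some power of $\fra$ annihilates $V^{\otimes k}$, and $\gamma_1,\dots,\gamma_k$ are linearly independent modulo that power.

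By Proposition~\ref{prop:hopf}, $K[\Gamma]$ is $(S,\mu/t)$-expanding. If $W$ is the span of $T$, then $W+WS$ is the span of $T\cup T\Sigma$, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vN}}
The next lemma is due to Golod~\cite{Go1,Go2}. We recall the argument, because we need the surplus to be positive and the conclusion to hold over all extension fields.

\begin{Lemma}\label{lem:golod}
For every field $K$ and every $m\geq 1$ there is a graded GS algebra $B=K\la U\ra/(R)$ with $|U|=m+1$ and the following property. If $B^+$ is the ideal generated by $U$, then for every extension $K'/K$ all $m$-generated subalgebras of $B^+\otimes K'$ are nilpotent.
\end{Lemma}

\begin{proof}
Give all generators degree $1$, fix $t$ with $\frac1{m+1}<t<\frac1m$, and put $\delta=(m+1)t-1>0$. For $n\geq 1$ consider the generic polynomials
$$f_i=\sum_{w}\xi_{i,w}\,w\qquad(1\leq i\leq m),$$
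where $w$ runs over the monomials in $U$ with $1\leq\deg w\leq n$, and the $\xi_{i,w}$ are commuting indeterminates. Let $q$ be the number of these indeterminates.

For $k\geq 1$, expand each of the $m^k$ products $f_{i_1}\cdots f_{i_k}$ as a polynomial in the $\xi_{i,w}$. It has at most $(k+1)^q$ coefficients. Each coefficient lies in $K\la U\ra$, and its nonzero homogeneous components have degrees between $k$ and $nk$. Let $R^{(n)}$ be the set of all these components. Then
$$H_{R^{(n)}}(t)\leq nk\,(k+1)^q(mt)^k.$$
Since $mt<1$, we can choose $k$ so that the right-hand side is less than $2^{-n-1}\delta$.

The set $R=\bigcup_n R^{(n)}$ defines a graded GS algebra with surplus at least $\delta/2$ at $t$. Any $m$ elements of $B^+\otimes K'$ are specializations of $f_1,\dots,f_m$ for some $n$, so all sufficiently long products of them vanish.
\end{proof}

Let $B$ be as in Lemma~\ref{lem:golod}, let $A$ be its completion, and let $J$ be the ideal given by Theorem~\ref{thm:main} for $S=U$. Define $N$ to be the image of $B^+$ in $A/J$. The span of $1$ in $A/J$ expands, so $N\neq 0$. Moreover, $N$ is a $U$-invariant subspace of $A/J$, so it is non-amenable. Since $N\otimes K'$ is a quotient of $B^+\otimes K'$, condition (ii) holds for $N$.

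Define $L$ to be the Lie subalgebra of $B$ generated by $U$. It is non-amenable by Theorem~\ref{thm:Lie}. Any $m$ elements of $L\otimes K'$ lie in a nilpotent associative subalgebra of $B^+\otimes K'$, so they generate a nilpotent Lie algebra. \qed

\begin{Remark}
For the same algebra $B$, Golod's group $\Gamma=\la 1+u:u\in U\ra$ lies in $1+B^+$, and all its $m$-generated subgroups are nilpotent. It is non-amenable by Theorem~\ref{thm:groups}. In characteristic $p$ it is a $p$-group, and in characteristic $0$ it is residually torsion-free nilpotent.
\end{Remark}

\subsection{Proof of Corollary~\ref{cor:betti}}
Let $\fra$ be the augmentation ideal of $K[\Gamma]$ and $A=\varprojlim K[\Gamma]/\fra^n$. Since $\dim\fra/\fra^2=b_1$, we can write $A=F/I$, where $|U|=b_1$, all generators have degree $1$, and $I\subseteq F_2$. We first recall why $I$ is generated as a closed ideal by at most $b_2$ elements; the argument is that of Stallings~\cite{St}.

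If $C$ is an augmented algebra with augmentation ideal $\mathfrak c$ and $\frb\subseteq\mathfrak c^2$ is an ideal, there is an exact sequence
$$\Tor_2^{C}(K,K)\to\Tor_2^{C/\frb}(K,K)\to\frb/(\mathfrak c\frb+\frb\mathfrak c)\to 0.$$
For $n\geq 2$, apply it to the two presentations of the algebra $K[\Gamma]/\fra^n=F/(I+F_n)$, as a quotient of $K[\Gamma]$ and as a quotient of the free algebra $K\la U\ra$. Comparing dimensions, we get
$$\dim\frac{I+F_n}{F_1I+IF_1+F_{n+1}}\leq b_2+\dim\frac{\fra^n}{\fra^{n+1}}.$$
Since $\fra^n/\fra^{n+1}\cong(I+F_n)/(I+F_{n+1})$, it follows that
$$\dim\frac{I+F_{n+1}}{F_1I+IF_1+F_{n+1}}\leq b_2\quad\mbox{for all } n\geq 2.$$
So the closure of $F_1I+IF_1$ has codimension at most $b_2$ in $I$, and a basis of a complement generates $I$ as a closed ideal.

Now suppose that $b_1\geq 3$ and $b_2<b_1^2/4$. At $t=2/b_1<1$ the surplus is at least $1-4b_2/b_1^2>0$. By Theorem~\ref{thm:groups}, the image of $\Gamma$ in $1+A_1$ is non-amenable, a contradiction. \qed

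\medskip
Every infinite quotient of a Kazhdan group is non-amenable. Our argument gives no such control over the quotients of $A/J$, so the full analogue of the main theorem of \cite{Er} is left open.

\begin{Question}
Does every graded GS algebra have an infinite-dimensional quotient all of whose infinite-dimensional quotients are non-amenable?
\end{Question}

\begin{thebibliography}{GSh}

\bibitem[AJN]{AJN} M. Ab\'ert, A. Jaikin-Zapirain and N. Nikolov, \textit{The rank gradient from a combinatorial viewpoint}, Groups Geom. Dyn. 5 (2011), 213--230.

\bibitem[Ba1]{Ba1} L. Bartholdi, \textit{On amenability of group algebras, I}, Israel J. Math. 168 (2008), 153--165.

\bibitem[Ba2]{Ba2} L. Bartholdi, \textit{Amenability of \{Lie, Group and Hopf\} algebras}, arXiv:2609.10373.

\bibitem[BG]{BG} J. P. Bell and B. Greenfeld, \textit{Amenability of monomial algebras, minimal subshifts and free subalgebras}, Int. Math. Res. Not. IMRN (2023).

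\bibitem[El]{El} G. Elek, \textit{The amenability of affine algebras}, J. Algebra 264 (2003), 469--478.

\bibitem[Er]{Er} M. Ershov, \textit{Kazhdan quotients of Golod-Shafarevich groups}, with appendices by M. Ershov and A. Jaikin-Zapirain and by A. Jaikin-Zapirain, Proc. Lond. Math. Soc. (3) 102 (2011), 599--636.

\bibitem[Er2]{Er2} M. Ershov, \textit{Golod-Shafarevich groups: a survey}, Internat. J. Algebra Comput. 22 (2012), 1230001.

\bibitem[EJ]{EJ} M. Ershov and A. Jaikin-Zapirain, \textit{Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. 677 (2013), 71--134.

\bibitem[Go1]{Go1} E. S. Golod, \textit{On nil-algebras and finitely approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 273--276.

\bibitem[Go2]{Go2} E. S. Golod, \textit{Some problems of Burnside type}, Proc. Internat. Congr. Math. (Moscow, 1966), Mir, Moscow, 1968, 284--289.

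\bibitem[GSh]{GSh} E. S. Golod and I. R. Shafarevich, \textit{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 261--272.

\bibitem[Gr]{Gr} M. Gromov, \textit{Entropy and isoperimetry for linear and non-linear group actions}, Groups Geom. Dyn. 2 (2008), 499--593.

\bibitem[La]{La} M. Lackenby, \textit{Expanders, rank and graphs of groups}, Israel J. Math. 146 (2005), 357--370.

\bibitem[LZ]{LZ} A. Lubotzky and E. Zelmanov, \textit{Dimension expanders}, J. Algebra 319 (2008), 730--738.

\bibitem[Ol]{Ol} A. Yu. Ol'shanskii, \textit{On the question of the existence of an invariant mean on a group}, Uspekhi Mat. Nauk 35 (1980), no.~4, 199--200.

\bibitem[Pe]{Pe} G. Petridis, \textit{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica 32 (2012), 721--733.

\bibitem[Sm]{Sm} A. Smoktunowicz, \textit{Makar-Limanov's conjecture on free subalgebras}, Adv. Math. 222 (2009), 2107--2116.

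\bibitem[St]{St} J. Stallings, \textit{Homology and central series of groups}, J. Algebra 2 (1965), 170--181.

\bibitem[Vi]{Vi} \`E. B. Vinberg, \textit{On the theorem concerning the infinite-dimensionality of an associative algebra}, Izv. Akad. Nauk SSSR Ser. Mat. 29 (1965), 209--214.

\end{thebibliography}

\end{document}
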